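\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathfrak X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bt}{\boldsymbol\theta}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[L\'evy-Khintchin theorem with a fixed denominator]{Equidistribution along rational trajectories and a Gaussian L\'evy-Khintchin theorem with a fixed denominator}
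\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of weighted best approximations of a random rational vector with denominator $q$ is asymptotically Gaussian. This holds in every dimension and for all weights, as $q\to\infty$ through all integers, with no average over $q$. In dimension one it is the central limit theorem for the Euclidean algorithm with a fixed denominator. We also remove the average over denominators from the Gaussian law for modular symbols and from the Cauchy law for Dedekind sums.

The proofs show that the two parts of a divergent trajectory in the space of lattices are asymptotically independent, using expansion in $SL_2(\Z/q\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$, $G=SL_{d+1}(\R)$ and $\Gamma=SL_{d+1}(\Z)$, and let $\mu$ be the invariant probability measure on the space $\X=G/\Gamma$ of unimodular lattices. Fix weights $w_1\geq\dots\geq w_d>0$ with sum $1$. For $t\in\R$ and $\bt\in\R^d$ put
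\[
a_t=\diag(e^{w_1t},\dots,e^{w_dt},e^{-t}),\qquad
u(\bt)=\begin{pmatrix}I_d&\bt\\0&1\end{pmatrix},\qquad
\Lambda_{\bt}=u(\bt)\Z^{d+1}.
\]
Let $\|\boldsymbol x\|_{\bw}=\max_i|x_i|^{1/w_i}$. A positive integer $m$ is a \emph{$\bw$-best denominator} of $\bt$ if, for this quasi-norm, $m\bt$ is strictly closer to $\Z^d$ than $m'\bt$ is for every $0<m'<m$.

For Lebesgue almost every $\bt$ the trajectory $a_t\Lambda_{\bt}$ equidistributes in $\X$ \cite{KSW}. Yang and Zhang \cite{YZ} deduced that the number of $\bw$-best denominators up to $Q$ is almost surely asymptotic to $\log Q/L_d(\bw)$, for a constant $L_d(\bw)>0$. This weighted L\'evy-Khintchin theorem builds on work of Cheung-Chevallier \cite{CC} and Shapira-Weiss \cite{SW}. Aggarwal and Ghosh \cite{AG1,AG2} have since obtained further generalizations, error terms and central limit theorems for best approximations of random real points.

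This article concerns the arithmetic form of the problem. Let $\mathcal R_q$ be the set of $\bp\in(\Z/q\Z)^d$ with $\gcd(\bp,q)=1$, and let $n_{\bw}(\bp/q)$ be the total number of $\bw$-best denominators of $\bp/q$. When $d=1$ this is, up to $O(1)$, the number of steps of the Euclidean algorithm on $(p,q)$.

Heilbronn \cite{Hei} found the mean number of steps for fixed $q$. Hensley \cite{Hen} proved that the number of steps is Gaussian when $q$ is also chosen at random, and Baladi-Vall\'ee \cite{BVa} refined this. Their method uses Dirichlet series in $q$ and so needs the average over $q$. For an individual $q$, the known results include Bykovskii's bound $O(\log q)$ for the variance \cite{By}, laws of large numbers and deviation estimates \cite{DS,DKMS}, and tail bounds for partial quotients \cite{ABH}. To our knowledge the limit law has remained open, even for prime $q$. Our main theorem determines it in all dimensions.

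\begin{theorem}\label{thm:main}
There is $\sigma=\sigma_d(\bw)>0$ with the following property. If $\bp$ is uniformly distributed in $\mathcal R_q$, then as $q\to\infty$ through all integers,
\[
\frac{n_{\bw}(\bp/q)-\log q/L_d(\bw)}{\sigma\sqrt{\log q}}
\]
converges in law to the standard Gaussian, and its second moment tends to $1$.
\end{theorem}

\begin{corollary}
Let $\ell(p/q)$ be the length of the continued fraction of $p/q$. There is $\sigma>0$ such that for every $z\in\R$,
\[
\lim_{q\to\infty}\frac1{\varphi(q)}\#\Big\{p\in(\Z/q\Z)^\times:\ \ell(p/q)\leq\frac{12\log2}{\pi^2}\log q+z\sigma\sqrt{\log q}\Big\}
=\int_{-\infty}^z\frac{e^{-x^2/2}}{\sqrt{2\pi}}\,dx.
\]
\end{corollary}

To describe the dynamical statement behind Theorem \ref{thm:main}, put
\[
T=\log q,\qquad t_*=\frac{T}{1+w_1},\qquad \tau(t)=\operatorname{dist}(t,\{0,t_*,T\}).
\]
The trajectory $a_t\Lambda_{\bp/q}$ diverges after time $T$. It imitates the trajectory of a Lebesgue random point only until time $t_*$, when the flow resolves the grid $q^{-1}\Z^d$. For $d=1$ the first half of the trajectory essentially determines $p$, and hence the second half. Nevertheless, correlations along the whole trajectory are those of the Haar measure. The space $\mathcal S$ of smooth functions and its norm $\cN$ are defined in Section \ref{sec:prelim}.

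\begin{theorem}\label{thm:multi}
For every $\epsilon>0$ and $r\geq1$ there is $\delta>0$ such that for all $q$, all $f_1,\dots,f_r\in\mathcal S$ and all $t_1,\dots,t_r\in[0,T]$ with $\tau(t_i)\geq\epsilon T$,
\[
\frac1{|\mathcal R_q|}\sum_{\bp\in\mathcal R_q}\prod_{i=1}^rf_i(a_{t_i}\Lambda_{\bp/q})
=\int_\X\prod_{i=1}^rf_i(a_{t_i}x)\,d\mu(x)+O_{\epsilon,r}\Big(q^{-\delta}\prod_{i=1}^r\cN(f_i)\Big).
\]
\end{theorem}

For the distribution of these lattices at the final time $T$, see \cite{EMSS}.

The same independence applies to two other limit laws that were known on average over $q$. For a nonzero cusp form $f$ of weight $2$ on $\Gamma_0(N)$, consider the modular symbol
\[
\langle p/q\rangle_f=\operatorname{Re}\Big(2\pi i\int_{i\infty}^{p/q}f(z)\,dz\Big).
\]
Mazur and Rubin \cite{MR} predicted that modular symbols are Gaussian, and Petridis and Risager \cite{PR} proved this on average over $q$. For a fixed prime $q$ the variance was computed in \cite{BFKMMS}. Vardi \cite{Va} proved, again on average over $q$, that the Dedekind sums $s(p,q)$ obey a Cauchy law.

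\begin{theorem}\label{thm:modular}
Let $p$ be uniformly distributed in $(\Z/q\Z)^\times$, and let $q\to\infty$ through all integers.
\begin{itemize}
\item[(1)] $\langle p/q\rangle_f/\sqrt{\log q}$ converges in law to a nondegenerate centered Gaussian.
\item[(2)] $2\pi s(p,q)/\log q$ converges in law to the standard Cauchy distribution.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(1)] Averaging over $q$ shows that the limiting variances in dimension one are those of \cite{Hen} and \cite{PR}. We do not obtain rates of convergence in the limit laws, or local limit theorems.
\item[(2)] The arithmetic input is Theorem \ref{thm:gap}. For prime $q$, estimates of this kind were derived from the Bourgain-Gamburd method \cite{BG} by Shkredov \cite{Sh} and by Moshchevitin-Murphy-Shkredov \cite{MMS}. The latter used them to join the two halves of a continued fraction in work on Zaremba's conjecture, and we borrow that idea. Expansion for arbitrary moduli and a fixed generating set is due to Bourgain and Varj\'u \cite{BV}. Our generating sets grow with $q$, so we give a direct proof for all moduli.
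\end{itemize}
\end{remark}

\subsection{Notations and conventions}
Implied constants, and the positive constants $C$ and $\delta$, may depend on $d$, $\bw$ and other fixed parameters, but not on $q$. They may change from line to line. We assume that $q$ is large, and we write $\Z_q=\Z/q\Z$. The letter $\ell$ denotes a prime from now on. For $i\neq j$ we put $n_{ij}(h)=I+hE_{ij}$. The supremum norm of a shortest nonzero vector of a lattice $x$ is $\lambda_1(x)$.

\subsection{Overview of the paper}
The lattices $\Lambda_{\bp/q}$ are indexed by points of the projective space over $\Z_q$. The part of the trajectory before $t_*$ hardly changes under small elements of one unipotent subgroup of $\Gamma$, and the part after $t_*$ hardly changes under small elements of another. After the preliminaries of Section \ref{sec:prelim}, we show in Section \ref{sec:gap} that these two invariance properties force independence. Section \ref{sec:equi} contains the proof of Theorem \ref{thm:multi}. Theorems \ref{thm:main} and \ref{thm:modular} are proved in Sections \ref{sec:best} and \ref{sec:modular}.

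\section{Preliminaries}\label{sec:prelim}

\subsection{Effective equidistribution and mixing}
Let $\mathcal S=C_c^\infty(\X)+\R$. Fix a sufficiently large integer $l$. Let $\cN(f)$ be the sum of the supremum norms of the derivatives of $f$ of order at most $l$, taken along a fixed basis of the Lie algebra. Then $\cN(ff')\ll\cN(f)\cN(f')$ and $\cN(f\circ g)\ll\|g\|^C\cN(f)$. Exponential mixing \cite{KM96} states that
\begin{equation}\label{eq:mixing}
|\mu(f\cdot f'\circ g)-\mu(f)\mu(f')|\ll\|g\|^{-\delta}\cN(f)\cN(f').
\end{equation}

Let $d_1$ be the number of weights equal to $w_1$. We use the abelian groups
\[
U^+=I+\sum_{i\leq d}\R E_{i,d+1},\qquad U^-=I+\sum_{i\leq d_1<j\leq d+1}\R E_{ji}.
\]
Each of them is the expanding horospherical subgroup of a diagonal flow $b_s$, which we normalize to expand it by the factor $e^s$.

\begin{lemma}\label{lem:horo}
Let $\kappa$ be a $U^\pm$-invariant probability measure on $\X$. For $s\geq0$, $0<\rho<1$ and $f\in\mathcal S$,
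\[
|\kappa(f)-\mu(f)|\ll\big(\rho^{-C}e^{-\delta s}+\kappa\{x:\lambda_1(b_{-s}x)<\rho\}\big)\cN(f).
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a standard bump function of integral $1$ on the $r$-ball of $U^\pm$. By \cite[Theorem 2.3]{KM12} (see \cite[Section 2]{BjG} for the dependence on $f$),
\[
\int\phi(u)f(b_sux)\,du=\mu(f)+O\big((r+r^{-C}e^{-\delta s})\cN(f)\big)
\]
whenever the injectivity radius at $x$ exceeds $2r$. That radius is $\gg\lambda_1(x)^{d+1}$. Take $r$ to be a small multiple of $\rho^{d+1}e^{-\delta's}$, with $\delta'$ small, and integrate against $b_{-s}\kappa$.
\end{proof}

The next lemma is a form of the usual passage from single to multiple equidistribution, cf.\ \cite{KSW,BjG}.

\begin{lemma}\label{lem:multiple}
Let $t_1\leq\dots\leq t_r$ and $F_i=f_i\circ a_{t_i}$, where $\cN(f_i)\leq1$. There is $\delta_r>0$ such that the following hold.
\begin{itemize}
\item[(1)] Let $\kappa$ be a $U^\pm$-invariant probability measure with $|\kappa(f\circ a_{t_i})-\mu(f)|\leq e^{-R}\cN(f)$ for all $i$ and all $f\in\mathcal S$. Then
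\[
\kappa(F_1\cdots F_r)=\mu(F_1\cdots F_r)+O_r(e^{-\delta_rR}).
\]
\item[(2)] If $R=t_{j+1}-t_j$, then
\[
\mu(F_1\cdots F_r)=\mu(F_1\cdots F_j)\mu(F_{j+1}\cdots F_r)+O_r(e^{-\delta_rR}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We treat $U^+$ and put $v(s)=n_{1,d+1}(s)$. For $U^-$, use $n_{d+1,1}(s)$ and reverse time. Let $g=t_r-t_{r-1}$. For $S\geq1$ let $f_S=S^{-1}\int_0^Sf_r\circ v(s)\,ds-\mu(f_r)$. The measure $a_{t_r}\kappa$ is $v$-invariant, and $\prod_{i<r}f_i\circ a_{t_i-t_r}$ changes by $O(Se^{-g})$ under $v(s)$ for $0\leq s\leq S$. By Cauchy-Schwarz, the hypothesis and \eqref{eq:mixing},
\begin{align}
|\kappa(F_1\cdots F_r)-\kappa(F_1\cdots F_{r-1})\mu(f_r)|
&\ll Se^{-g}+\kappa(f_S^2\circ a_{t_r})^{1/2}\notag\\
&\ll Se^{-g}+(S^{-\delta}+S^Ce^{-R})^{1/2}.\label{eq:peel}
\end{align}
This also holds for $\kappa=\mu$, with any $R$.

We prove (1) by induction on $r$. Let $\eta$ be small compared with $\delta_{r-1}$. If $g\leq\eta R$, merge the last two functions into $f_{r-1}\cdot f_r\circ a_g$, whose norm is $O(e^{C\eta R})$, and apply the induction hypothesis. If $g>\eta R$, a suitable $S$ makes \eqref{eq:peel} exponentially small in $R$ for both $\kappa$ and $\mu$, and the induction hypothesis applies again. For $r=j+1$, part (2) follows from \eqref{eq:peel}. The same induction gives it for larger $r$.
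\end{proof}

\subsection{Approximate groups}
A finite symmetric set $A$ containing the identity is a \emph{$K$-approximate group} if $A^2$ is covered by $K$ left translates of $A$. In that case $|A^m|\leq K^{m-1}|A|$. Moreover, for every subgroup $U$, the set $A^4\cap U$ is covered by $K^3$ translates of $A^2\cap U$.

Ruzsa's covering lemma says that if $|W+Z|\leq K|W|$ in an abelian group, then $Z$ is covered by $K$ translates of $W-W$. We also need the weighted Balog-Szemer\'edi-Gowers theorem.

\begin{lemma}[{\cite[Section 1.4]{Tao}}]\label{lem:BSG}
Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2\geq K^{-1}\|\nu\|_2$, where $K\geq2$. Then there are a $K^C$-approximate group $A$ and an element $x$ with $|A|\leq K^C\|\nu\|_2^{-2}$ and $\nu(xA)\geq K^{-C}$. The constant $C$ is absolute.
\end{lemma}

\section{Opposite unipotent averages modulo $q$}\label{sec:gap}

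The main result of this section is the following.

\begin{theorem}\label{thm:gap}
Given $\epsilon>0$ and $N\in\mathbb N$, there is $\delta>0$ with the following property. Let $H\geq q^\epsilon$ be an integer. Let $F$ be a vector in a unitary representation of $SL_2(\Z_q)$ which is orthogonal to all vectors fixed by $n_{12}(1)$. Then
\[
\Big\|\frac1{H^2}\sum_{0\leq h,h'<H}n_{21}(Nh')n_{12}(h)F\Big\|\ll q^{-\delta}\|F\|.
\]
\end{theorem}

\subsection{A product theorem}
The following argument has the outline of Helfgott's \cite{Hel}. Step 1 adapts the proof of the Larsen-Pink inequality given in \cite{Ko}. Steps 3 and 4 are a sum-product argument in the spirit of \cite{BKT}. It is elementary here because products of small integers occupy many residue classes.

\begin{proposition}\label{prop:product}
Let $k,M\in\mathbb N$ and $q\leq M^k$. Let $K\geq10$ be at least the number of divisors of every positive integer up to $(2M)^k$. Let $A\subset SL_2(\Z_q)$ be a $K$-approximate group containing $n_{12}(I)$ and $n_{21}(J)$, where $I,J\subset\Z\cap[-M,M]$ each have at least $M/K$ elements. Then $|A|\geq K^{-C}q^3$, where $C$ depends only on $k$.
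\end{proposition}

\begin{proof}
Write $X\lesssim Y$ for $X\leq K^CY$ with $C=C(k)$. We may assume that $M$ exceeds any fixed power of $K$, since otherwise $q\lesssim1$. Call $x$ an \emph{almost unit} if $\gcd(x,q)\lesssim1$. Multiplication by an almost unit has fibers of size $\lesssim1$ on $\Z_q$. We use the following fact, in which $B$ is any constant.
\begin{itemize}
\item[$(*)$] If $\gcd(x,y,q)\lesssim1$, then $x+hy$ is an almost unit for all but $MK^{-B}$ integers $|h|\leq2M$.
\end{itemize}
Indeed, the $h$ with $\gcd(x+hy,q)=e\gcd(x,y,q)$ lie in one class modulo $e$. So the divisors $e>K^{B+2}$ of $q$ account for at most $K(4MK^{-B-2}+1)$ values of $h$. With $B=3$, the exceptions form at most $1\%$ of $I$ or of $J$. Fix an almost unit $h\in I$.

\smallskip
\emph{Step 1. The set $E=Ae_1$ of first columns satisfies $|E|^3\lesssim|A|^2$.}

For a primitive vector $v={}^t(a,c)=ge_1$ put
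\[
t_v=gn_{12}(h)g^{-1}=1+hN_v,\qquad N_v=\begin{pmatrix}-ac&a^2\\-c^2&ac\end{pmatrix}.
\]
The matrix $N_v$ determines $v$ up to a square root of $1$ in $\Z_q$. Hence $v\mapsto t_v$ has fibers of size $\lesssim1$.

Call a triple $(v_1,v_2,v_3)$ \emph{generic} if the three determinants $\det(v_i,v_j)$ are almost units. Choose $g=n_{21}(h_3)n_{12}(h_2)n_{21}(h_1)\in A^3$ at random, with $h_1,h_3\in J$ and $h_2\in I$. For a primitive row $\phi$ and a primitive column $v$, the coefficient of $h_2$ in $\phi gv$ is the product of the first entry of $\phi n_{21}(h_3)$ and the second entry of $n_{21}(h_1)v$. Three applications of $(*)$ show that $\phi gv$ is an almost unit with probability at least $0.97$. By averaging, there are $g_2,g_3\in A^3$ such that $(v_1,g_2v_2,g_3v_3)$ is generic for at least half of the triples in $E^3$. Thus $(A^4e_1)^3$ contains at least $|E|^3/2$ generic triples.

It now suffices to show that, on these triples, the map
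\[
(v_1,v_2,v_3)\longmapsto(t_{v_1}^{-1}t_{v_2},\,t_{v_1}^{-1}t_{v_3})\in A^{18}\times A^{18}
\]
has fibers of size $\lesssim1$. Fix a generic triple $(v_j)$. Any triple $(v_j')$ with the same image satisfies $t_{v_j'}=(1+m)t_{v_j}$ for $j=1,2,3$, for a single $1+m\in SL_2(\Z_q)$. Put $z=\tr m$. Taking traces and determinants gives
\[
h\tr(mN_{v_j})=-z\quad(j=1,2,3),\qquad z+\det m=0.
\]
We have $\tr(mN_v)=a^2m_{21}+ac(m_{22}-m_{11})-c^2m_{12}$. By Vandermonde's formula, the linear map $m\mapsto\big(\tr m,(h\tr(mN_{v_j}))_j\big)$ has determinant
\[
\Delta=\pm2h^3\prod_{i<j}\det(v_i,v_j),
\]
which is an almost unit. Cramer's rule gives $\Delta m=zm_0$, where $m_0$ depends only on the fixed triple. So each $z$ allows $\lesssim1$ matrices $m$, and
\[
z(\Delta^2+z\det m_0)=0\quad\text{in }\Z_q.
\]
There are at most $K$ possibilities for $e=\gcd(z,q)$. Given $e$, we have $z\equiv0\pmod e$ and $z\det m_0\equiv-\Delta^2\pmod{q/e}$. If these congruences have a solution, then $\gcd(e,q/e)$ and $\gcd(\det m_0,q/e)$ both divide $\gcd(\Delta^2,q)$. The number of solutions is at most the product of these two numbers, hence $\lesssim1$. This completes Step 1.

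\smallskip
\emph{Step 2. There are few lower left entries.}

Let $\cI=\{x\in\Z_q:n_{12}(x)\in A^2\}$ and $\cJ=\{x\in\Z_q:n_{21}(x)\in A^2\}$. The stabilizer of $e_1$ is $n_{12}(\Z_q)$, so $|\cI|\geq|A|/|E|\gtrsim|A|^{1/3}$. By transposition, $|\cJ|\gtrsim|A|^{1/3}$ as well.

Let $\mathcal C$ be the set of almost units that occur as lower left entries of elements of $A^4$. For each $c\in\mathcal C$ choose such an element $g_c$. For $x,x'\in\cI$, the matrix $n_{12}(x)g_cn_{12}(x')\in A^8$ determines $c$, $cx$ and $cx'$. Therefore $|\mathcal C||\cI|^2\lesssim|A|$, and
\begin{equation}\label{eq:entries}
|\mathcal C|\lesssim|A|^{1/3}\lesssim|\cJ|.
\end{equation}

\smallskip
\emph{Step 3. Many dilates of $\cJ$ are commensurable.}

For subsets of $\Z_q$, write $Z\preceq Z'$ if $Z$ is covered by $\lesssim1$ translates of $Z'$. This relation is transitive and is preserved by dilations. We have $\cJ=-\cJ$ and $\cJ+\cJ\preceq\cJ$.

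For $y\in J$ put $r_y=1+hy$ and $Z_y=(y+r_y\cJ)\cap\mathcal C$. The lower left entry of $n_{21}(x)n_{12}(h)n_{21}(y)$ is
\[
y+r_yx=x+y(1+hx).
\]
By $(*)$, for each $x\in\cJ$, both this entry and $r_y$ are almost units for at least half of the $y\in J$. Hence
\begin{equation}\label{eq:Zy}
\sum_{y\in J}|Z_y|\gtrsim M|\cJ|.
\end{equation}
By Cauchy-Schwarz and \eqref{eq:entries}, $\sum_{y,y'}|Z_y\cap Z_{y'}|\gtrsim M^2|\cJ|$. So there is $y_0\in J$ such that $W_y=Z_y\cap Z_{y_0}$ has size $\gtrsim|\cJ|$ for $\gtrsim M$ values of $y$.

Put $r=r_{y_0}$. For these $y$ we have $|W_y+r_y\cJ|\leq|\cJ+\cJ|\lesssim|W_y|$. Ruzsa's lemma gives
\[
r_y\cJ\preceq W_y-W_y\subset r(\cJ+\cJ)\preceq r\cJ.
\]
It follows that $h(y-y_0)\cJ\subset r_y\cJ+r\cJ\preceq r\cJ$. We have found a set $J'$ of $\gtrsim M$ nonzero integers in $[-2M,2M]$ such that $hy\cJ\preceq r\cJ$ for every $y\in J'$.

\smallskip
\emph{Step 4. Conclusion.}

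Let $S=\{h^ky_1\cdots y_k\bmod q:y_i\in J'\}$. By the assumption on divisors, the products $y_1\cdots y_k$ take $\gtrsim M^k$ integer values. These values are at most $(2M)^k$ in absolute value, and $q\leq M^k$. Hence $|S|\gtrsim q$.

Iterating Step 3 gives $x\cJ\preceq r^k\cJ$ for each $x\in S$. Since $J$ reduces into $\cJ$, one translate of $r^k\cJ$ contains $xy$ for $\gtrsim M$ values $y\in J$. Taking differences, we get $xb\in r^k(\cJ+\cJ)$ for $\gtrsim M$ integers $|b|\leq2M$. By $(*)$ with $B$ large, $\gtrsim M$ of these $b$ are almost units. Therefore a single almost unit $b$ works for $\gtrsim q$ elements $x\in S$, and $q\lesssim|\cJ+\cJ|\lesssim|\cJ|$.

Finally, \eqref{eq:Zy} gives $|\cJ|\lesssim|\mathcal C|$, and then \eqref{eq:entries} gives $q\lesssim|A|^{1/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
We may assume that the representation $\pi$ is irreducible. Let its \emph{level} be the least $e\mid q$ such that $\pi$ factors through $SL_2(\Z_e)$. A root of unity $\zeta$ of order $e'>1$ satisfies
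\begin{equation}\label{eq:geom}
\Big|\frac1H\sum_{0\leq h<H}\zeta^h\Big|\leq\min(1,e'/H).
\end{equation}
This proves the theorem if $e\leq H^{1/2}$. Let $\omega$ be the law of $n_{21}(Nh')n_{12}(h)$. For the remaining levels it suffices to prove $\|\pi(\omega)\|\ll e^{-\delta}$. Since $H\geq e^\epsilon$, we may replace $q$ by $e$ and assume that $\pi$ has level $q$.

We first recall why $\dim\pi\gg q^{1/2}$. If $q=\ell^m$, the conjugates of $n_{12}(\ell^{m-1})$ generate the kernel of reduction modulo $\ell^{m-1}$. So $\pi(n_{12}(1))$ has an eigenvalue of order $\ell^m$. Conjugating by diagonal matrices produces at least $\varphi(\ell^m)/4$ distinct eigenvalues. In general $\pi$ is a tensor product over the prime powers in $q$, and the bound follows.

We now follow \cite{BG}. Let $\nu_0=\check\omega*\omega$, where $\check\omega$ is the image of $\omega$ under inversion, and let $\nu_{j+1}=\nu_j*\nu_j$. Let $\eta>0$ be small. Since $q^{-3/2}\leq\|\nu_j\|_2\leq1$, some $j\leq2/\eta$ satisfies $\|\nu_{j+1}\|_2\geq q^{-\eta}\|\nu_j\|_2$. Let $A$ be given by Lemma \ref{lem:BSG}. Fixing all but the last two factors of $\nu_j$, we find $g$ such that
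\[
g\,n_{21}(Nh')n_{12}(h)\in A
\]
for a proportion at least $q^{-C\eta}$ of the pairs $(h,h')$.

Put $k=\lceil1/\epsilon\rceil$ and $M_0=\lceil q^{1/k}\rceil\leq H$. For some $h'$, this membership holds for $\gg q^{-C\eta}M_0$ values of $h$ in one interval of length $M_0$. Likewise, for some $h=h_0$, it holds for that many values of $h'$ in one such interval. Taking quotients shows that
\[
A'=n_{12}(h_0)A^2n_{12}(-h_0)
\]
satisfies the hypotheses of Proposition \ref{prop:product}, with $M=NM_0$ and $K=q^{C\eta}$. Here the hypothesis on divisors holds because $q$ is large.

Hence $\|\nu_j\|_2^2\leq q^{-3+C\eta}$, where $C$ depends only on $k$. Choose $\eta$ with $C\eta\leq1/4$. Plancherel's formula gives
\[
\dim\pi\cdot\|\pi(\omega)\|^{2^{j+2}}=\dim\pi\cdot\|\pi(\nu_j)\|^2\leq q^3\|\nu_j\|_2^2\leq q^{1/4}.
\]
As $j\leq2/\eta$, the theorem follows. \qed

\subsection{Higher dimensions}
Let $P^+$ be the average of the elements of $U^+$ with off-diagonal entries in $\{0,1,\dots,H-1\}$. Let $P^-$ be the average of the elements of $U^-$ with off-diagonal entries in $\{0,N,\dots,N(H-1)\}$.

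\begin{corollary}\label{cor:gap}
Let $H\geq q^\epsilon$. In any unitary representation of $SL_{d+1}(\Z_q)$, every $F$ orthogonal to the $U^+(\Z)$-fixed vectors satisfies $\|P^-P^+F\|\ll q^{-\delta}\|F\|$, where $\delta=\delta(\epsilon,N)>0$.
\end{corollary}

\begin{proof}
Each of $P^\pm$ is a product of commuting contractions, one for each matrix entry. Decompose $F$ along the characters $\xi\in\Z_q^d\setminus\{0\}$ of $U^+(\Z_q)$. We may assume that the first nonzero coordinate of $\xi$ has the same index $j$ for all characters that occur.

If $j\leq d_1$, apply Theorem \ref{thm:gap} to the copy of $SL_2$ in the coordinates $j$ and $d+1$.

If $j>d_1$, use the factor of $P^-$ that averages $n_{j1}(Nh)$. This element preserves $\xi_j$, so we may assume that $\xi_j$ is fixed, of additive order $e>1$. If $e\leq H^{1/2}$, then $\|P^+F\|\leq H^{-1/2}\|F\|$ by \eqref{eq:geom}. Otherwise, note that $n_{j1}(Nh)P^+F$ involves only characters with $\xi_1=-Nh\xi_j$. Two of these vectors are therefore orthogonal unless $e\mid N(h-h')$. So their average has norm $\ll H^{-1/4}\|F\|$.
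\end{proof}

\section{Equidistribution along rational trajectories}\label{sec:equi}

Let $\Y=\mathbb P^d(\Z_q)$ be the set of primitive vectors in $\Z_q^{d+1}$ modulo units, with the uniform probability measure. For $y\in\Y$ put
\[
L_y=\Z y+q\Z^{d+1},\qquad D_t=a_t\diag(q^{-1},\dots,q^{-1},1),\qquad x_t(y)=D_tL_y\in\X.
\]
Then $L_{\gamma y}=\gamma L_y$ for $\gamma\in\Gamma$, and $x_t([\bp:1])=a_t\Lambda_{\bp/q}$. Define
\[
\Y^+=\{y:\gcd(y_{d+1},q)=1\},\qquad\Y^-=\{y:\gcd(y_1,\dots,y_d,q)=1\}.
\]
The set $\Y^\pm$ is $U^\pm(\Z)$-invariant, and $U^+(\Z)$ is transitive on $\Y^+$. We identify $\mathcal R_q$ with $\Y^0=\Y^+\cap\Y^-$, and we write $\E$ for the average over it. The measure of $\Y^0$ is at least $\prod_{\ell\mid q}(1-1/\ell)^2\gg(\log T)^{-2}$.

Conjugation by $D_t$ multiplies $E_{i,d+1}$ by $e^{(1+w_i)t-T}$. For $i\leq d_1<j\leq d$, it multiplies $E_{d+1,i}$ by $e^{T-(1+w_1)t}$ and $E_{ji}$ by $e^{-(w_1-w_j)t}$. Attach the sign $+$ to times in $[0,t_*]$ and the sign $-$ to times in $[t_*,T]$. We can then fix $0<c<w_d/4$ such that, for $t$ of sign $\pm$,
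\begin{equation}\label{eq:contract}
\|D_tuD_t^{-1}-I\|\ll e^{-4c\tau(t)}\|u-I\|\qquad(u\in U^\pm).
\end{equation}

\subsection{Equidistribution at a single time}
For an integer $H\geq1$, let $\kappa_H^\pm$ be the law of $D_0uL_y$. Here $y$ is uniform in $\Y^0$, and $u\in U^\pm$ has independent uniform entries in $[0,H)$. The measure $\kappa^\pm=\kappa_q^\pm$ is $U^\pm$-invariant, because $U^\pm(q\Z)$ fixes every $L_y$.

\begin{lemma}\label{lem:sieve}
The total variation distance between $\kappa_H^\pm$ and $\kappa^\pm$ is $O(H^{-1/8}\exp(CT^{1/4}))$.
\end{lemma}

\begin{proof}
Let $P_H$ be the average over the elements of $U^\pm(\Z)$ with entries in $[0,H)$. Splitting $u$ into its integer and fractional parts, we see that it suffices to bound $\|(P_H-P_q)1_{\Y^0}\|_2$.

We have $1_{\Y^0}=\prod_{\ell\mid q}\chi_\ell$, where $\chi_\ell$ depends only on $y\bmod\ell$. Write $\chi_\ell=\bar\chi_\ell+\chi_\ell'$, where $\bar\chi_\ell$ is the average over $U^\pm(\Z/\ell\Z)$. Then $\|\bar\chi_\ell\|_2\leq1$ and $\|\chi_\ell'\|_2^2\leq\|1-\chi_\ell\|_2^2\leq2/\ell$.

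For squarefree $e\mid q$, the term $\prod_{\ell\mid e}\chi_\ell'\prod_{\ell\nmid e}\bar\chi_\ell$ involves only characters of $U^\pm(\Z)$ of order $e$. These terms are orthogonal, and the one with $e=1$ is $P_q1_{\Y^0}$. By \eqref{eq:geom},
\[
\|(P_H-P_q)1_{\Y^0}\|_2^2\leq\sum_e\Big(\frac eH\Big)^{1/4}\prod_{\ell\mid e}\frac2\ell=H^{-1/4}\prod_{\ell\mid q}(1+2\ell^{-3/4}).
\]
Since $q$ has at most $2T$ prime factors, the last product is at most $\exp(CT^{1/4})$.
\end{proof}

\begin{lemma}\label{lem:short}
Let $t\in[0,T]$, and let $b\in G$ be diagonal with entries in $[e^{-c\tau(t)},e^{c\tau(t)}]$. For $0<\rho<1$, the proportion of $y\in\Y^0$ with $\lambda_1(bx_t(y))<\rho$ is $O((\rho^{d+1}+q^{-c})\log T)$.
\end{lemma}

\begin{proof}
Write $ba_t=\diag(\rho/r_1,\dots,\rho/r_d,\rho/Q)$. Then
\[
r_i<e^{c\tau(t)-w_dt}\leq1,\qquad Q<e^{t+c\tau(t)}\leq q,\qquad Qr_1\cdots r_d=\rho^{d+1}.
\]
A vector shorter than $\rho$ gives an integer $0<m<Q$ such that $mp_i/q$ is within $r_i$ of $\Z$ for all $i$. Moreover $m\bp\neq0$ in $\Z_q^d$, because $\bp\in\mathcal R_q$.

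Fix $m$ and put $e=\gcd(m,q)$. For $\bp$ uniform in all of $\Z_q^d$, these conditions hold with probability at most
\[
\prod_i(2r_i+e/q)-(e/q)^d\ll r_1\cdots r_d+(e/q)\max_ir_i.
\]
By the divisor bound, $\sum_{m<Q}\gcd(m,q)\ll Qq^c$. Summing over $m$ therefore gives $O(\rho^{d+1}+q^{3c-w_d})$. Finally, $|\mathcal R_q|\gg q^d/\log T$.
\end{proof}

\begin{proposition}\label{prop:single}
If $t$ has sign $\pm$ and $\tau(t)\geq T^{1/3}$, then for $f\in\mathcal S$,
\[
|\kappa^\pm(f\circ a_t)-\mu(f)|+|\E f(x_t)-\mu(f)|\ll e^{-\delta\tau(t)}\cN(f).
\]
\end{proposition}

\begin{proof}
Put $s=c\tau(t)$ and $H=\lceil e^s\rceil$. The distance in Lemma \ref{lem:sieve} is then $O(e^{-s/9})$. By \eqref{eq:contract}, the measure $a_t\kappa_H^\pm$ is obtained from the law of $x_t$ by displacements in $U^\pm$ of size $O(e^{-3s})$. So it suffices to bound the first term.

These displacements only shrink under $b_{-s}$. Hence Lemma \ref{lem:short} gives
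\[
a_t\kappa^\pm\{x:\lambda_1(b_{-s}x)<\rho\}\ll(\rho+q^{-c})\log T+e^{-s/9}.
\]
Now apply Lemma \ref{lem:horo} with $\rho=e^{-\delta's}$ for a small $\delta'>0$.
\end{proof}

\subsection{Independence of the two parts}

\begin{lemma}\label{lem:indep}
Let $H=\lceil q^\epsilon\rceil$, and let $F^\pm$ be functions supported on $\Y^\pm$ and bounded by $1$. Suppose that each element occurring in $P^\pm$ changes $F^\pm$ by $O(q^{-\epsilon})$ in $L^2(\Y)$. Then
\[
\E(F^+F^-)=\E F^+\,\E F^-+O(q^{-\delta}).
\]
\end{lemma}

\begin{proof}
Let $m$ be the mean of $F^+$ on $\Y^+$. By transitivity, $F=F^+-m1_{\Y^+}$ is orthogonal to all $U^+(\Z)$-invariant functions. By Corollary \ref{cor:gap},
\[
\langle F,\overline{F^-}\rangle=\langle P^-P^+F,\overline{F^-}\rangle+O(q^{-\epsilon})=O(q^{-\delta}).
\]
Dividing by the measure of $\Y^0$ and decreasing $\delta$, we get $\E(F^+F^-)=m\E F^-+O(q^{-\delta})$. The case $F^-=1_{\Y^-}$ shows that $m=\E F^++O(q^{-\delta})$.
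\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
Assume that $\cN(f_i)\leq1$. Let $\Pi^\pm$ be the product of the $f_i\circ a_{t_i}$ over the times of sign $\pm$. By \eqref{eq:contract}, the functions $F^\pm(y)=1_{\Y^\pm}(y)\Pi^\pm(x_0(y))$ satisfy the hypothesis of Lemma \ref{lem:indep}, with $N=1$ and with $c\epsilon$ in place of $\epsilon$. So the average in the theorem equals $\E F^+\,\E F^-+O(q^{-\delta})$.

By \eqref{eq:contract} and Lemma \ref{lem:sieve} with $H=\lceil q^{c\epsilon}\rceil$, we have $\E F^\pm=\kappa^\pm(\Pi^\pm)+O(q^{-\delta})$. By Proposition \ref{prop:single} and Lemma \ref{lem:multiple}(1), this equals $\mu(\Pi^\pm)+O(q^{-\delta})$. The two groups of times are at least $2\epsilon T$ apart. Hence Lemma \ref{lem:multiple}(2) gives $\mu(\Pi^+)\mu(\Pi^-)=\mu(\Pi^+\Pi^-)+O(q^{-\delta})$.
\end{proof}

\section{Almost smooth functions and weighted best approximations}\label{sec:best}

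\subsection{A central limit theorem}
We use the class of functions considered in \cite{YZ}, enlarged by allowing the approximants to be constant near infinity.

\begin{definition}
A Borel function $\Phi$ on $\X$ is \emph{almost smooth} if there are uniformly bounded functions $\Phi_\eta^\pm\in\mathcal S$, for $0<\eta<1$, such that
\[
\Phi_\eta^-\leq\Phi\leq\Phi_\eta^+,\qquad\mu(\Phi_\eta^+-\Phi_\eta^-)\ll\eta,\qquad\cN(\Phi_\eta^\pm)\ll\eta^{-C}.
\]
\end{definition}

Apply \eqref{eq:mixing} to $\Phi_\eta^-$, with $\eta$ a small power of $e^{-|t|}$. This shows that $\mu(\Phi\cdot\Phi\circ a_t)-\mu(\Phi)^2$ decays exponentially in $|t|$. Let $\sigma^2(\Phi)$ be its integral over $\R$. Then
\begin{equation}\label{eq:var}
\operatorname{Var}_\mu\Big(\int_0^s\Phi\circ a_t\,dt\Big)=\sigma^2(\Phi)s+O(1).
\end{equation}

\begin{theorem}\label{thm:clt}
Let $\Phi$ be almost smooth, and let $y$ be uniform in $\Y^0$. As $q\to\infty$, the variable $T^{-1/2}\int_0^T(\Phi(x_t(y))-\mu(\Phi))\,dt$ converges in law to the centered Gaussian of variance $\sigma^2(\Phi)$, and its second moment tends to $\sigma^2(\Phi)$.
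\end{theorem}

\begin{proof}
The times with $\tau(t)<T^{1/3}$ contribute $O(T^{1/3})$ to the integral, and we discard them. Put $\eta=T^{-10}$. The integral of $(\Phi_\eta^+-\Phi_\eta^-)(x_t)$ over the remaining times is nonnegative and is $O(T)$. By Proposition \ref{prop:single} its mean is $O(T^{-9})$, so it tends to $0$ in $L^2$. We may thus replace $\Phi-\mu(\Phi)$ by $f=\Phi_\eta^--\mu(\Phi_\eta^-)$. This function is uniformly bounded and has $\cN(f)\ll T^C$. Its covariances under $\mu$ differ from those of $\Phi$ by $O(T^{-10})$.

Fix a small $\epsilon>0$. The set $\{T^{1/3}\leq\tau\leq\epsilon T\}$ has four components. Cut each of them into intervals $W$ on which $R\leq\tau\leq(1+c')R$, where $R$ runs through a geometric progression and $c'$ is a small constant. For $t,t'\in W$, apply Proposition \ref{prop:single} at time $t$ to $f\cdot f\circ a_{t'-t}$. Together with \eqref{eq:var} this gives
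\[
\E\Big(\int_Wf(x_t)\,dt\Big)^2\ll R+T^Ce^{(Cc'-\delta)R}\ll R.
\]
By the triangle inequality, these intervals together contribute $O(\sqrt{\epsilon T})$ in $L^2$, with a constant independent of $\epsilon$.

The remaining set $\mathcal T=\{\tau\geq\epsilon T\}$ consists of two intervals of total length $(1-4\epsilon)T$. Put $Z=T^{-1/2}\int_{\mathcal T}f\circ a_t\,dt$. By Theorem \ref{thm:multi}, for every $r$,
\[
\E Z(x_0)^r=\mu(Z^r)+O(T^{Cr}q^{-\delta})=\mu(Z^r)+o(1).
\]
Under $\mu$, the variable $Z$ has mean $0$ and variance $(1-4\epsilon)\sigma^2(\Phi)+o(1)$.

We estimate its higher cumulants as in \cite{BjG}. The joint cumulant of $f\circ a_{t_1},\dots,f\circ a_{t_r}$ is a polynomial in their mixed moments. It vanishes when these moments factor over a partition into two blocks. By Lemma \ref{lem:multiple}(2), it is therefore $O(T^{-r})$ if two consecutive times differ by more than $C_r\log T$. In all cases it is $O(1)$. Hence the $r$-th cumulant of $Z$ is $O(T^{1-r/2}(\log T)^{r-1})$, which tends to $0$ for $r\geq3$.

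So all moments of $Z(x_0)$ converge to those of the centered Gaussian of variance $(1-4\epsilon)\sigma^2(\Phi)$. Letting $\epsilon\to0$ proves both assertions.
\end{proof}

\subsection{The counting function}
Write a vector of $\R^{d+1}$ as $v=(v',h)$ and call $h$ its \emph{height}. Say that $h>0$ is a \emph{record} of a lattice $\Lambda$ if some $(v',h)\in\Lambda$ satisfies $\|v'\|_{\bw}<\|z'\|_{\bw}$ for every nonzero $(z',h')\in\Lambda$ with $0\leq h'<h$. The records of $\Lambda_{\bt}$ are the $\bw$-best denominators of $\bt$. Applying $a_t$ multiplies all records by $e^{-t}$.

Let $\Phi(\Lambda)$ be the number of records of $\Lambda$ in $[1,e)$. This is essentially the number of visits in unit time to the cross-section used in \cite{SW,YZ}.

\begin{lemma}\label{lem:smooth}
The function $\Phi$ is bounded by $2^{d+1}$ and is almost smooth.
\end{lemma}

\begin{proof}
Suppose that there are more than $2^{d+1}$ records in $[1,e)$. Then two of the corresponding vectors have $v'$ in the same orthant and heights differing by less than $1$. Their difference contradicts the definition of the smallest of these records.

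By Minkowski's theorem, a vector giving a record satisfies $h\|v'\|_{\bw}\leq1$. Thus, near $\Lambda$, the function $\Phi$ is determined by the following data for the nonzero vectors of $\Lambda$ in $B=[-3,3]^{d+1}$: the order of their heights, among themselves and relative to $0$, $1$ and $e$, and the order of their quasi-norms. We bound the measure of the set $\mathcal D_\eta$ of lattices on whose $\eta$-neighborhood $\Phi$ is not constant.

Put $\rho=\eta^{w_d/4}$. By Siegel's formula, outside a set of measure $O(\rho)$, every nonzero vector of $\Lambda\cap4B$ has height at distance at least $\rho$ from $0$, $1$ and $e$. Fix such a $\Lambda$, and let $\boldsymbol s$ be uniform in $[0,1]^d$. The vectors of $u(\boldsymbol s)\Lambda\cap B$ come from $\Lambda\cap2B$. The heights in $\Lambda\cap 2B$ are $\rho$-separated, so this set has $O(\rho^{-1})$ elements. For small $\eta$, all comparisons of heights are stable under perturbations of size $\eta$.

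The quasi-norm is Lipschitz on bounded sets. So $u(\boldsymbol s)\Lambda\in\mathcal D_\eta$ only if there are nonzero $v\neq\pm z$ in $\Lambda\cap2B$, of heights $h$ and $h'$, and indices $i,j$, such that
\[
\big||v_i+s_ih|^{1/w_i}-|z_j+s_jh'|^{1/w_j}\big|\ll\eta.
\]
If $i\neq j$, then for fixed $s_j$ this confines $|v_i+s_ih|$ to an interval of length $O(\eta^{w_d})$. If $i=j$, it gives $|v_i\pm z_i+s_i(h\pm h')|\ll\eta^{w_d}$ for one choice of sign. Since $|h|,|h\pm h'|\geq\rho$, either event has probability $O(\eta^{w_d}/\rho)$. By the invariance of $\mu$,
\[
\mu(\mathcal D_\eta)\ll\rho+\rho^{-3}\eta^{w_d}\ll\eta^{w_d/4}.
\]

Now take the infimum and the supremum of $\Phi$ over $\eta$-neighborhoods, and convolve each with a bump function of radius $\eta$ on $G$. Use a smooth cutoff in the region $\lambda_1\asymp\eta$ to make them equal to $0$ and $2^{d+1}$, respectively, near infinity. The resulting functions enclose $\Phi$ and have norm $O(\eta^{-C})$. They agree outside a set of measure $O(\eta^{w_d/4})$. Renaming $\eta$ finishes the proof.
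\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Phi_s(\Lambda)$ be the number of records in $[1,e^s)$. Since $\Phi$ is bounded,
\[
\Phi_s=\int_0^s\Phi\circ a_t\,dt+O(1).
\]
Evaluate this at $\Lambda_{\bt}$ for a Lebesgue typical $\bt$. Equidistribution \cite{KSW} and the weighted L\'evy-Khintchin theorem \cite{YZ} then give $\mu(\Phi)=1/L_d(\bw)$.

The last best denominator of $\bp/q$ is $q$, so $n_{\bw}(\bp/q)=\Phi_T(\Lambda_{\bp/q})+1$. Theorem \ref{thm:clt} and Lemma \ref{lem:smooth} now give the result, provided that $\sigma^2(\Phi)>0$.

Suppose that $\sigma^2(\Phi)=0$, and choose $s>0$ with $s\mu(\Phi)\notin\Z$. By \eqref{eq:var}, the Birkhoff sums of $\Phi_s-s\mu(\Phi)$ under $a_s$ are bounded in $L^2(\mu)$. Hence $\Phi_s-s\mu(\Phi)=\psi\circ a_s-\psi$ for some real $\psi\in L^2(\mu)$. As $\Phi_s$ is integer valued, $e^{2\pi i\psi}$ is an eigenfunction of $a_s$ with eigenvalue different from $1$. This contradicts mixing.
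\end{proof}

\section{Modular symbols and Dedekind sums}\label{sec:modular}

In this section $d=1$. We take $0<p<q$, and we let $0<\bar p<q$ be the inverse of $p$ modulo $q$. Let $j(b)\in\{1,\dots,N\}$ be the class of $b$ modulo $N$, and put $t_q=T/2-T^{1/3}$. The next proposition transfers limit laws from real numbers to fractions with denominator $q$.

\begin{proposition}\label{prop:transfer}
Let $\beta>0$, and let $S_0,\dots,S_N$ be real Borel functions on $[0,1]\times[0,\infty)$. Assume the following for each $j$, where $x$ is uniform in $[0,1]$.
\begin{itemize}
\item[(i)] $t^{-\beta}S_j(x,t)$ converges in law to a measure $\nu$ that does not depend on $j$.
\item[(ii)] As $t\to\infty$ and then $\epsilon\to0$, the difference $t^{-\beta}(S_j(x,t)-S_j(x,t'))$ tends to $0$ in probability, uniformly in $t'\in[(1-\epsilon)t,t]$.
\item[(iii)] If $|x_1-x_2|\leq\rho e^{-2t}$ with $\rho<1$, and no fraction of denominator at most $2e^t$ lies in the closed interval between $x_1$ and $x_2$, then $S_j(x_1,t)-S_j(x_2,t)=O(\rho)$.
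\end{itemize}
Then $t_q^{-\beta}\big(S_0(p/q,t_q),\,S_{j(\bar p)}(\bar p/q,t_q)\big)$ converges in law to $\nu\otimes\nu$.
\end{proposition}

\begin{proof}
Let $\xi$ be uniform in $[0,H)$, where $H=\lceil\exp(T^{1/3})\rceil$. Put $x=(p+\xi)/q$ and $x'=(\bar p+N\xi)/q$. Apply the computation in Lemma \ref{lem:sieve} to the indicator functions of $\gcd(m,q)=1$ and of $\gcd(j+Nm,q)=1$, for $m\in\Z_q$. It shows that, up to $o(1)$ in total variation, $x$ is uniform on $[0,1]$. Likewise $x'$ is uniform and independent of $j(\bar p)$.

For any given $t\leq t_q$, condition (iii) shows that replacing $p/q$ and $\bar p/q$ by $x$ and $x'$ changes $S_j(\cdot,t)$ by $o(1)$ in probability. So (i) and (ii) hold for each of the two coordinates at such times. By (ii), it remains to prove that the coordinates are asymptotically independent at time $t=(1-\epsilon)T/2$, for each small $\epsilon>0$.

For $\lambda,\lambda'\in\R$ and $0\leq b<q$ put
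\[
F^+([b:1])=\exp\big(i\lambda t^{-\beta}S_0(b/q,t)\big),\qquad
F^-([1:b])=\exp\big(i\lambda't^{-\beta}S_{j(b)}(b/q,t)\big).
\]
The groups $U^\pm(\Z)$ act by translating $b$. By (iii), a translation by $O(q^{\epsilon/4})$ changes $F^+$ by $O(q^{-3\epsilon/4})$, outside a proportion $O(q^{-3\epsilon/4})$ of the $b$. The same holds for $F^-$ if the translation is divisible by $N$. Since $[p:1]=[1:\bar p]$, Lemma \ref{lem:indep} shows that the joint characteristic function factors up to $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modular} (1)]
The form $\alpha=\operatorname{Re}(2\pi if(z)\,dz)$ is closed, $\Gamma_0(N)$-invariant and bounded in the hyperbolic metric. We may restrict $q$ to one class modulo $N$. Let $\gamma=\left(\begin{smallmatrix}p&*\\q&\bar p\end{smallmatrix}\right)\in SL_2(\Z)$. The coset $\Gamma_0(N)\gamma$ depends only on $j=j(\bar p)$, and so does $\alpha_j=\gamma^*\alpha$. For classes $j$ that do not occur, put $\alpha_j=\alpha$. Define
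\[
S_0(x,t)=\int_{i\infty}^{x+ie^{-2t}}\alpha,\qquad S_j(x,t)=\int_{i\infty}^{-x+ie^{-2t}}\alpha_j.
\]
We have $\gamma(-\bar p/q+iy)=p/q+i/(q^2y)$. Cutting the path of integration at $p/q+i/q$ therefore gives
\[
\langle p/q\rangle_f=S_0(p/q,t_q)-S_{j(\bar p)}(\bar p/q,t_q)+O(T^{1/3}).
\]

Condition (iii) holds because the forms are closed and bounded. Up to $O(1)$, each $S_j(x,t)$ is the integral of $\alpha$ over a geodesic segment of length $2t$, which starts on a fixed arc of an expanding horocycle. Thickening that arc in the weak stable direction changes the integral by $O(1)$. It also gives an initial law with bounded density with respect to the Liouville measure.

By \cite{GL}, the integral of $\alpha$ over a Liouville random segment of length $2t$, divided by $\sqrt t$, converges to a nondegenerate centered Gaussian. By Eagleson's theorem \cite{Ea}, the limit is the same for every absolutely continuous initial law. This gives (i) with $\beta=1/2$. Condition (ii) follows from the same limit theorem, the bounded density and the invariance of the Liouville measure. Now apply Proposition \ref{prop:transfer}.
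\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modular} (2)]
Let $c_i(x)$ and $q_i(x)$ be the partial quotients of $x$ and the denominators of its convergents. Take $N=1$ and
\[
S_0(x,t)=S_1(x,t)=S(x,t)=\sum_{i\geq1:\ q_i(x)\leq e^t}(-1)^{i+1}c_i(x).
\]
Condition (iii) holds, because the interval on which $c_1,\dots,c_i$ are prescribed has endpoints of denominator at most $2q_i$.

Let $L=\pi^2/(12\log2)$. By the central limit theorem for $\log q_i$ \cite{Ph}, the sum has $t/L+O(t^{2/3})$ terms with probability tending to $1$. Any $O(t^{2/3})$ partial quotients with prescribed indices have sum $o(t)$ in probability. So we may sum over $i\leq t/L$ instead.

Under the Gauss measure, $c_1-c_2$ is symmetric, and $|c_1-c_2|>z$ has probability asymptotic to $2/(z\log2)$. Apply the stable limit theorem for Gibbs-Markov maps \cite{AD} to this function and the square of the Gauss map. It shows that $n^{-1}\sum_{i\leq n}(-1)^{i+1}c_i$ converges to the centered Cauchy law of scale $\pi/(2\log2)$. With \cite{Ea} and stationarity, this gives (i) and (ii), where $\beta=1$ and $\nu$ is the centered Cauchy law of scale $6/\pi$.

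Write $p/q=[0;c_1,\dots,c_n]$ with $n$ odd. Then $\bar p/q=[0;c_n,\dots,c_1]$, and by \cite{Hi},
\[
12s(p,q)=\sum_{i=1}^n(-1)^{i+1}c_i+O(1).
\]
The denominator of $[0;c_n,\dots,c_i]$ is $\asymp q/q_{i-1}$. Hence no index is counted in both $S(p/q,t_q)$ and $S(\bar p/q,t_q)$. An index counted in neither satisfies $q_i>e^{t_q}$ and $q_{i-1}\ll e^{T-t_q}$. There are $O(T^{1/3})$ such indices.

Suppose that one of them has $c_i>T^{1/2}$. The $(i-1)$-st convergent gives
\[
\lambda_1(a_t\Lambda_{p/q})\leq\max(e^t/q_i,\ q_{i-1}e^{-t}).
\]
This is $O(T^{-1/4})$ at some integer time $t=T/2+O(T^{1/3})$. By Lemma \ref{lem:short}, that has probability $O(T^{-1/6}\log T)$. So with probability tending to $1$,
\[
12s(p,q)=S(p/q,t_q)+S(\bar p/q,t_q)+O(T^{5/6}).
\]
By Proposition \ref{prop:transfer}, $12s(p,q)/T$ converges to the mean of two independent variables of law $\nu$. This mean again has law $\nu$, which proves the claim.
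\end{proof}

\end{document}
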